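# Maximal KAM tori with polynomial decay for the nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct full-dimensional invariant tori with amplitudes $|u_j|\asymp\varepsilon(1+|j|)^{-p}$ for the nonlinear Schrödinger equation with a convolution potential, in every space dimension and for every sufficiently large $p$. This answers a question of Kuksin and Bourgain for this equation. On the circle the tori exist for most potentials, and each small datum in $H^p$ generates an almost periodic solution for most potentials.

## 1. Introduction

Consider
$$
iu_t=-\Delta u+V*u+f(|u|^2)u,\qquad x\in\mathbb T^d. \tag{1}
$$
Here $f(y)=\sum_{q\ge1}f_qy^q$ is real analytic near $0$. We write $u=\sum u_je^{ij\cdot x}$, and $(V*u)_j=V_ju_j$ with $V\in\ell^\infty(\mathbb Z^d,\mathbb R)$. Put $\langle j\rangle=1+|j|$ and $\|u\|_{H^p}^2=\sum\langle j\rangle^{2p}|u_j|^2$.

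Kuksin [K, Problem 7.1] asked whether Hamiltonian PDEs have full-dimensional KAM tori whose actions decay like a power of $|j|$. See also Bourgain [B1, §3].

### Previous results

- Bourgain [B2] constructed tori with actions $e^{-c\sqrt{|j|}}$ for $d=1$. This was extended to $e^{-c|j|^\theta}$, $0<\theta<1$, in [CLSY, BMP2].
- The slowest decay previously reached is $\exp(-c\log^\sigma|j|)$ with $\sigma>2$. It is due to Cong [C] for $d=1$ and to Cong, Wu and Wu [CWW] for all $d$. These tori consist of $C^\infty$ functions.
- Biasco, Massetti and Procesi [BMP3] reached finite regularity, but only with a sparse set of excited modes.
- Biasco, Corsi, Gentile and Procesi [BCGP] proved that, for most smooth potentials, most small Gevrey data give almost periodic solutions.
- Without a potential, infinite-dimensional tori were constructed in [BGR, BP]. Their actions decay very fast, and they are not known to satisfy two-sided bounds on every mode.
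- Tong and Li [TL] constructed special Diophantine potentials for which tori with polynomial decay do not persist. Their paper of October 2026 also surveys the problem.

### Results

Let $a_j=\varepsilon\langle j\rangle^{-p}$. A *maximal torus with amplitudes $a$ and frequency $\omega$* is an injective map $U$ on $\mathbb T^{\mathbb Z^d}$, continuous into $H^s$ for $s<p-d/2$, with the following properties:

- $\omega$ is rationally independent;
- $t\mapsto U(\theta-\omega t)$ solves (1) for every $\theta$;
- $|U_j(\theta)-a_je^{i\theta_j}|\le\varepsilon a_j$ for all $j$ and $\theta$.

No point of such a torus lies in $H^{p-d/2}$.

**Theorem 1.** *Let $d=1$, and let the $V_j$ be independent and uniform in $[-\frac12,\frac12]$. There is an absolute constant $p_0$ such that the following hold for $p\ge p_0$ and $0<\varepsilon\le\varepsilon_0(p,f)$.*

*(a) With probability at least $1-\varepsilon^{1/400}$, equation (1) has a maximal torus with amplitudes $\varepsilon\langle j\rangle^{-p}$.*

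*(b) Fix any $u^0$ with $\|u^0\|_{H^p}=\varepsilon$. With probability at least $1-\varepsilon^{1/400}$, the solution with datum $u^0$ is global and almost periodic in $H^p$, and for some real sequence $\omega$,*
$$
\sup_{t\in\mathbb R}\Big\|u(t)-\sum_je^{-i\omega_jt}u^0_je^{ijx}\Big\|_{H^p}\le\varepsilon^2 .
$$

From now on, either $d\ge1$ and $m>0$, or $d=1$ and $m=0$. Put
$$
\Xi=\{\xi\in\mathbb R^{\mathbb Z^d}:|\xi_j|\le\langle j\rangle^{-m}\},\qquad \omega_j=|j|^2+\xi_j .
$$

**Theorem 2.** *There are $p_0,\alpha>0$, depending only on $d$ and $m$, with the following property. Let $p\ge p_0$ and $0<\varepsilon\le\varepsilon_0(d,m,p,f)$. For all $\xi\in\Xi$ outside a set of uniform product measure at most $\varepsilon^\alpha$, there is $V$ with $|V-\xi|_\infty\le\varepsilon$ for which (1) has a maximal torus with amplitudes $\varepsilon\langle j\rangle^{-p}$ and frequency $\omega$.*

We do not optimize $p_0$. In Theorem 2, as in [B2, C, CWW], the potential is chosen after the frequency.

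### Method

We start from the mechanism that Procesi and Stolovitch [PS], building on [B2, BMP1], use to turn a formal linearization into an analytic one in Gevrey spaces. Momentum conservation gives each monomial with a distinguished index a nonnegative weight, which is additive under Poisson brackets. A quadratic scheme pays for its small divisors by giving up a fraction of this weight at each step.

Polynomial decay corresponds to logarithmic weights, and then the required fractions are not summable. We therefore give up weight only on those monomials that are resonant at the current scale, and propagate this loss through brackets. Proposition 5 shows that the weight is never exhausted. It rests on a new Diophantine condition, which controls whole families of small divisors.

Counting divisors scale by scale goes back to Siegel, Bruno and Eliasson. The projections and counterterms below follow [B2, BMP2]. Decaying corrections $\xi_j$ were used for $d\ge2$ in [CWW].

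### Notation

Let $\|x\|_{\mathbb Z}=\operatorname{dist}(x,\mathbb Z)$, and put
$$
w(j)=\log(e+|j|),\qquad \vartheta(j,j')=\min_\pm\log(1+|j\pm j'|).
$$
The function $w\ge1$ is subadditive and $\vartheta$ is a pseudometric. The scales are
$$
L_n=(3/2)^nL_0,\qquad \delta_n=e^{-L_n},
$$
where $L_0\ge3$ is sufficiently large in terms of $d$ and $m$. No constant depends on $L_0$. Integer vectors indexed by $\mathbb Z^d$ are finitely supported, and $|\ell|=\sum|\ell_j|$.

## 2. A Diophantine condition for forests

For an integer vector $k\neq0$, put
$$
q(k)=\sum_j\log_2(1+|k_j|)+\max_{j\in\operatorname{supp}k}w(j).
$$
Note that $q(k)\ge|\operatorname{supp}k|$.

Call a probability $\mathbb P$ on $\Xi$ *tame* if, for all linearly independent integer vectors $k_1,\dots,k_r$ and all $\epsilon_i>0$,
$$
\mathbb P\big(\|\xi\cdot k_i\|_{\mathbb Z}<\epsilon_i\text{ for all }i\big)\le\prod_ie^{(m+3)q(k_i)}\epsilon_i . \tag{2}
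$$

The uniform product measure is tame. Indeed, choose sites $j_1,\dots,j_r$ giving a nonzero minor, ordered so that $j_i\in\operatorname{supp}k_i$, and condition on the other coordinates. The vector $(\xi_{j_i}\bmod1)_i$ has density at most $\prod\langle j_i\rangle^m$, and a nonsingular integer matrix preserves Haar measure on $(\mathbb R/\mathbb Z)^r$.

A *labelled forest* is a finite rooted forest in which each node $B$ carries an integer vector $k_B\ne0$ and an integer level $n(B)\ge0$. The level of a node is strictly larger than the levels of its children. Write
$$
L(B)=L_{n(B)},\qquad \Sigma_B=\operatorname{supp}k_B,\qquad Z_B=\{0\}\cup\bigcup_{B'\text{ child of }B}\Sigma_{B'},
$$
$$
\Delta(B)=\sum_{j\in\Sigma_B}\vartheta(j,Z_B),\qquad \operatorname{cost}(B)=\log L(B)+q(k_B)+\Delta(B).
$$

**Proposition 3.** *There is $C_1=C_1(d,m)\ge1$ with the following property. For $0<\nu\le1$, let $\mathcal G_\nu$ be the Borel set of those $\xi\in\Xi$ such that*
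$$
\nu\sum_BL(B)\le C_1\sum_B\operatorname{cost}(B) \tag{3}
$$
*for every labelled forest whose nodes all satisfy $\|\xi\cdot k_B\|_{\mathbb Z}<e^{-\nu L(B)}$. Then $\mathbb P(\Xi\setminus\mathcal G_\nu)\le2e^{-\nu L_0/6}$ for every tame $\mathbb P$.*

The vectors $k_B$ may satisfy many linear relations, so (2) does not apply directly. Call a nonempty finite list $\mathsf x=((n_i,k_i))_i$ *independent* if, for each $n$, the vectors with $n_i=n$ are linearly independent.

**Lemma 4.** *There is a function $K$ from lists to $\mathbb N\cup\{\infty\}$, with $\sum_{\mathsf x}e^{-2K(\mathsf x)}\le2$, such that the labels of any labelled forest can be partitioned into independent lists $\mathsf x_1,\dots,\mathsf x_r$ satisfying*
$$
\sum_iK(\mathsf x_i)\le C(d)\sum_B\operatorname{cost}(B).
$$

*Proof.* **The partition.** Start at a root with $Z=\emptyset$, and explore its tree depth first. On reaching a node $B$, proceed as follows.

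- If $\Sigma_B\subset Z$, *cut* $B$ and skip its descendants.
- Otherwise *keep* $B$, explore its children, and afterwards add $\Sigma_B$ to $Z$.

The starting node is kept. The kept nodes form a subtree $\mathcal C$, which we call a *cluster*. Repeat the procedure from every cut node and every other root, each time starting with $Z=\emptyset$. This partitions the forest into clusters. The *successors* of $\mathcal C$ are the clusters rooted at its cut nodes. Write $\operatorname{cost}(\mathcal C)=\sum_{B\in\mathcal C}\operatorname{cost}(B)$.

If two nodes of $\mathcal C$ have the same level, neither is an ancestor of the other. So the support of the earlier one is already in $Z$ when the later one is reached. Each kept vector therefore has a site outside the supports of all earlier kept vectors of its level. Hence the labels of $\mathcal C$ form an independent list.

We now encode this list by a binary string. We use self-delimiting codes, in which $x\in\mathbb Z$ or $x\in\mathbb Z^d$ takes $O(1+\log(1+|x|))$ bits and a plane tree with $N$ nodes takes $O(N)$ bits.

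**The support of the root of $\mathcal C$ takes $O(\operatorname{cost}(\mathcal C))$ bits.** When $\Sigma_B$ is added to $Z$, the supports of all children of $B$, kept or cut, are already in $Z$. Attach each new site $j\in\Sigma_B$ to a $\vartheta$-nearest point $j'\in Z_B$, writing $j=\pm j'+x$ with $|x|$ minimal.

This makes the final set $Z\cup\{0\}$ a tree rooted at $0$. It has at most $\sum_{\mathcal C}q(k_B)$ edges and total $\vartheta$-length at most $\sum_{\mathcal C}\Delta(B)$. Record its shape, the signs and the displacements $x$. One further bit per site identifies the support of the root of $\mathcal C$.

**The whole list.** Record the shape of the tree formed by $\mathcal C$ and its cut nodes, indicating which nodes are cut. Record the support of each cut node by applying the preceding step to the corresponding successor.

Then treat the nodes $B\in\mathcal C$ with children before parents, so that $Z_B$ is known when $B$ is treated. For each point of $Z_B$, in lexicographic order, list the signs and displacements of the sites of $\Sigma_B$ assigned to it as a nearest point. Finally record the entries of $k_B$ and the level of $B$. This takes $O(|Z_B|+\operatorname{cost}(B))$ bits, and $|Z_B|\le1+\sum_{B'\text{ child}}q(k_{B'})$.

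The total length is at most
$$
C\Big(\operatorname{cost}(\mathcal C)+\sum_{\mathcal C'\text{ successor of }\mathcal C}\operatorname{cost}(\mathcal C')\Big).
$$
Each cluster is a successor at most once, so these lengths have the required sum.

The decoding rule does not depend on the forest. Let $K(\mathsf x)$ be the least length of a string that decodes to $\mathsf x$. Then $\sum e^{-2K(\mathsf x)}\le\sum_{N\ge0}2^Ne^{-2N}\le2$. ∎

*Proof of Proposition 3.* For an independent list put $L(\mathsf x)=\sum L_{n_i}$ and $q(\mathsf x)=\sum q(k_i)$. Call the list *resonant* if $\|\xi\cdot k_i\|_{\mathbb Z}<e^{-\nu L_{n_i}}$ for all $i$.

Select a basis from the $k_i$ greedily, in decreasing order of level. The number of selected vectors of level $\ge n$ is at least the number of all vectors of level $n$. Therefore
$$
L(\mathsf x)\le\sum_{i\text{ selected}}\ \sum_{n\le n_i}L_n\le3\sum_{i\text{ selected}}L_{n_i}.
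$$
By (2), the list is resonant with probability at most $\exp\big((m+3)q(\mathsf x)-\nu L(\mathsf x)/3\big)$. If
$$
\nu L(\mathsf x)>6(m+3)\big(K(\mathsf x)+q(\mathsf x)\big), \tag{4}
$$
this probability is at most $e^{-\nu L_0/6}e^{-2K(\mathsf x)}$.

So, outside a set of probability $2e^{-\nu L_0/6}$, no resonant independent list satisfies (4). Summing the reverse inequality over the lists of Lemma 4 gives (3). ∎

Fix the constants
$$
\beta=\min\Big(\frac1{28C_1},\frac1{1+m}\Big),\qquad
\nu=\begin{cases}1,&m=0,\\ m\beta/2,&m>0,\end{cases}\qquad
\eta=\min\Big(\frac\beta5,\frac{\nu}{42C_1}\Big),
$$
and put $\mathcal G=\mathcal G_1\cap\mathcal G_\nu$. For every tame $\mathbb P$,
$$
\mathbb P(\Xi\setminus\mathcal G)\le4\delta_0^{\nu/6}. \tag{5}
$$
If $\xi\in\mathcal G$, then $\omega$ is rationally independent. To see this, apply (3) to a single node with a fixed vector and let its level tend to infinity.

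## 3. The total cost of resonances

A *letter* is a pair $a=(j,\sigma)\in\mathbb Z^d\times\{\pm1\}$. Its *site* is $j$ and its conjugate is $\bar a=(j,-\sigma)$.

A *word* is a nonempty finite multiset $A$ of letters satisfying mass and momentum conservation:
$$
\sum\sigma=0,\qquad \sum\sigma j=0 .
$$
Let $A_a$ be the multiplicity of $a$ in $A$, let $|A|=\sum A_a$, and let $\ell(A)=\sum\sigma e_j$. A word is *reduced* if $|A|\le|\ell(A)|+2$, that is, if at most one conjugate pair can be removed from it.

A *rooted word* $(A,a)$ is a word with a distinguished occurrence of the letter $a$. Among its other letters, fix one with largest $|j|$ and call it the *main* letter. The remaining $|A|-2$ letters are *side* letters. Put
$$
c(A,a)=\sum_{\text{side letters}}w(j).
$$

Let $\mathcal R_n(\xi)=\{\ell\ne0:|\omega\cdot\ell|<\delta_n\}$. A *derivation* is a finite expression built by the following rules. Each derivation has a rooted word as its *result*.

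1. **Vertex.** A rooted word is a derivation, and is its own result.
2. **Joining.** Suppose two derivations have results $(A,a)$ and $(A',\bar b)$. A non-root occurrence of $b$ in $A$ may be joined to the root of $A'$. The result is $(A+A'-b-\bar b,a)$.
3. **Deletion.** Two conjugate non-root letters may be deleted from the result.
4. **Marking.** Suppose the result $(A,a)$ is reduced, $\ell(A)\in\mathcal R_n(\xi)$, and all marks made so far in the derivation have level $<n$. Then the derivation may be marked at level $n$. The result is unchanged.

A *mark* of a derivation $T$ is a marked subderivation $B$, and $L(B)=L_n$ if its level is $n$. Let $c(T)$ be the sum of $c(v)$ over the vertices $v$ of $T$.

**Proposition 5.** *There is $C_0=C_0(d,m)$ such that, for every $\xi\in\mathcal G$ and every derivation $T$,*
$$
\sum_{B\text{ mark of }T}L(B)\le C_0\,c(T).
$$

*Proof.* The vertices of $T$ form a rooted tree, and each subderivation occupies a connected subtree. Marks are nested or disjoint, and distinct marks of equal level are disjoint.

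**Step 1: strands.** The *legs* of a subderivation $B$ are the letters of its vertices that are not joined inside $B$. They consist of the letters of its result and the deleted pairs. So the vector $\ell(B)$ of its result equals $\sum\sigma e_j$, summed over its legs.

Start at a non-root letter of a vertex of $B$. As long as the current letter is joined inside $B$ to the root of a vertex $v$, pass through $v$ to its main letter. This walk ends at a leg.

A walk that starts at a side letter is a *side strand*, and it ends at a *side leg*. The *main strand* starts at the root of $B$, passes through the top vertex to its main letter, and continues in the same way to the *main leg*.

Every non-root leg ends exactly one strand, and exactly one strand passes through each vertex. By momentum conservation, passing through $v$ changes the site, up to sign, by a signed sum of the side sites of $v$. In particular, it moves the site a $\vartheta$-distance at most $c(v)$.

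**Step 2: irregular marks.** Call a mark *regular* if $c(B)\le L(B)^2$ and $c(v)\le\eta L(B)$ for all its vertices.

At most $c(T)/L_n^2$ marks of level $n$ violate the first condition. Together they contribute at most $c(T)\sum L_n^{-1}\le c(T)$ to $\sum L(B)$. The marks that violate the second condition contribute at most
$$
\sum_v\ \sum_{n:\,L_n<c(v)/\eta}L_n\le3c(T)/\eta .
$$

**Step 3: near and far marks.** Let $B$ be regular and write $L=L(B)$. Let $(j,\sigma)$ be its root and $(j',\sigma')$ its main leg. There are at most $L^2$ side letters in $B$, and the norms of their sites sum to at most $L^2e^{\eta L}\le e^{2\eta L}$. Consequently
$$
|\sigma j+\sigma'j'|\le e^{2\eta L},\qquad |j''|\le e^{2\eta L}\ \text{ for the site $j''$ of each side leg.} \tag{6}
$$

Call $B$ *near* if $|j|\le e^{\beta L}$. In that case put $k_B=\ell(B)$, so that $\|\xi\cdot k_B\|_{\mathbb Z}<e^{-L}$.

Otherwise call $B$ *far*, and put $k_B=\ell(B)-\sigma e_j-\sigma'e_{j'}$. By (6), $|j'|\ge e^{\beta L}/2$, and neither $j$ nor $j'$ is the site of a side leg. Also $k_B\neq0$, because otherwise mass and momentum conservation would give $\ell(B)=0$. We claim that
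$$
\|\xi\cdot k_B\|_{\mathbb Z}<e^{-\nu L}.
$$

If $m>0$, the left side is at most $e^{-L}+2^{m+1}e^{-m\beta L}$, which proves the claim.

If $d=1$ and $m=0$, we use Bourgain's observation on the two largest indices [B2]. Suppose that $\sigma e_j+\sigma'e_{j'}\ne0$. Then $|\sigma j^2+\sigma'j'^2|\ge|j|$. This is clear when $\sigma=\sigma'$, and otherwise it follows from $1\le|j-j'|\le e^{2\eta L}$. Hence
$$
|\omega\cdot\ell(B)|\ge e^{\beta L}-2-L^2(e^{4\eta L}+1)>1,
$$
a contradiction. So $k_B=\ell(B)$, and the claim holds.

Let $\mathcal F$ be either the family of near marks, with $h=2\beta$, or the family of far marks, with $h=3\eta$. Ordered by nesting, $\mathcal F$ is a labelled forest. Each $B\in\mathcal F$ has the following properties.

- **(i)** $w\le hL(B)$ on $\Sigma_B$ and on the sites of all side legs.
- **(ii)** The sites of the root and of the main leg are at $\vartheta$-distance at most $hL(B)$.
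- **(iii)** At most two undeleted side legs have their site outside $\Sigma_B$.

The first two follow from (6). For (iii), $\ell(B)$ vanishes at such a site, and the result of $B$ is reduced.

**Step 4: the terms $\Delta(B)$.** Let $B_1,\dots,B_r$ be the children of $B$ in $\mathcal F$. Let $O(B)$ be the set of vertices of $B$ that lie in no $B_i$. We show that
$$
\Delta(B)\le2hL(B)+2\sum_{v\in O(B)}c(v)+3h\sum_iL(B_i). \tag{7}
$$

The sites of the root and main leg, if they lie in $\Sigma_B$, contribute at most $2hL(B)$. Every other site of $\Sigma_B$ carries an undeleted side leg. Choose one such leg for each site, and bound its distance to $Z_B$ by following its strand.

- A strand that starts at a side letter of a vertex in $O(B)$ starts within distance $w$ of $0$. These starting distances total at most $\sum_{O(B)}c(v)$.
- A strand that starts in $B_i$ reaches a side leg of $B_i$, and we follow it only from there. This leg is undeleted in $B_i$, since it is later joined or survives in $B$. By (iii) its site is in $Z_B$, with at most two exceptions for each $i$. By (i) the exceptions contribute at most $2hL(B_i)$.
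- Afterwards the strands pass through vertices $v\in O(B)$, moving by at most $c(v)$. They also cross children $B_i$ from root to main leg, moving by at most $hL(B_i)$. Each such vertex or child is crossed by at most one strand.

This proves (7). The sets $O(B)$ are disjoint, so
$$
\sum_{\mathcal F}\Delta(B)\le2c(T)+5h\sum_{\mathcal F}L(B).
$$

**Step 5: the terms $q(k_B)$.** Let $N(B)$ be the number of side legs of $B$ whose site has norm greater than $L(B)^{1/(2d)}$. There are at most $3^dL(B)^{1/2}$ sites of smaller or equal norm, and $|k_B|\le L(B)^2+2$. Using (i), we obtain for large $L_0$
$$
\log L(B)+q(k_B)\le N(B)+2hL(B).
$$

For a side letter $x$ of a vertex of $T$, let $W(x)$ be $w(x)$ plus the sum of $c(v)$ along its strand in $T$. Then $\sum_xW(x)\le2c(T)$, and $w\le W(x)$ at every site of this strand.

A leg counted by $N(B)$ lies on the strand of some side letter $x$ in $B$. For given $x$ and $n$, at most one mark of level $n$ contains $x$. If the corresponding leg is counted, then $W(x)\ge\frac1{2d}\log L_n\ge\frac n{5d}$. This allows at most $6dW(x)$ levels. Hence $\sum_{\mathcal F}N(B)\le12d\,c(T)$.

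**Step 6: conclusion.** Steps 4 and 5 give
$$
\sum_{\mathcal F}\operatorname{cost}(B)\le14d\,c(T)+7h\sum_{\mathcal F}L(B).
$$
Apply (3), with parameter $1$ for the near family and parameter $\nu$ for the far family. By the choice of $\beta$ and $\eta$, the last term is absorbed into the left side of (3). Each family therefore contributes at most $28dC_1c(T)/\nu$. Together with Step 2, this proves the proposition. ∎

## 4. A counterterm theorem

Put $\Gamma=200C_0$ and $p_0=\Gamma+d+3$, and let $p\ge p_0$. An *$\varepsilon$-profile* is a sequence $\rho_j=r_j\langle j\rangle^{-p}$ such that
$$
0<r_j=r_{-j}\le\varepsilon,\qquad r_{j+k}\le\langle k\rangle^2r_j .
$$
Write $|z|_\rho=\sup|z_j|/\rho_j$ and $\mathbb B=\{z\in\mathbb C^{\mathbb Z^d}:|z|_\rho\le1\}$. Choose $L_0$ so that $\delta_0=\varepsilon^{1/60}$.

**Proposition 6.** *For $\varepsilon\le\varepsilon_0(d,m,p,f)$ and any $\varepsilon$-profile, there are sequence-valued maps $\lambda$ and $\Psi$ on $\mathcal G\times\mathbb B$, with $\lambda$ real, that are Borel for the product topologies and have the following properties.*

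1. *The map $(\xi,z)\mapsto(\lambda,\Psi-z)$ has supremum and Lipschitz constant at most $\varepsilon^{5/4}$ in the norm $\max(|\cdot|_\infty,|\cdot|_\rho)$.*
2. *$\lambda(\xi,e^{i\theta}z)=\lambda(\xi,z)$, and each coordinate of $\Psi(\xi,e^{i\theta}z)$ is continuous in $\theta\in\mathbb T^{\mathbb Z^d}$.*
3. *The function $t\mapsto\Psi(\xi,e^{-i\omega t}z)$ solves (1) with $V=\xi+\lambda(\xi,z)$.*

The proof occupies the rest of this section.

Write $u_{(j,+)}=u_j$ and $u_{(j,-)}=\bar u_j$, and treat these as independent complex variables. Hamiltonians are series $F=\sum_AF_Au^A$ over words, and constants are discarded. Set
$$
(X_F)_a=-i\sigma_a\partial_{\bar a}F,\qquad \operatorname{ad}_SF=\{S,F\}=dF\cdot X_S .
$$
Equation (1) with $V=\xi+\lambda$ has Hamiltonian $D+\sum\lambda_j|u_j|^2+P$, where
$$
D=\sum\omega_j|u_j|^2,\qquad P=\sum_{q\ge1}\frac{f_q}{q+1}\int_{\mathbb T^d}|u|^{2q+2}\frac{dx}{(2\pi)^d}.
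$$
We have $\{u^A,D\}=i\,(\omega\cdot\ell(A))\,u^A$.

### 4.1. Multipliers and parameters

For $\ell\neq0$ and $x=\omega\cdot\ell$, put
$$
\psi_n(\ell)=\frac{ix}{\max(x^2,\delta_n^2)},\qquad \chi_n(\ell)=\Big(1-\frac{x^2}{\delta_n^2}\Big)_+ .
$$
Then $ix\psi_n=\chi_n-1$. Put $\psi_n(0)=\chi_n(0)=0$. These functions act on series by multiplying $u^A$ by their value at $\ell(A)$.

To obtain Lipschitz bounds, we treat two sets of data at once. Let $\xi,\xi'\in\mathcal G$ and $0\le I_j,I_j'\le\rho_j^2$. Suppose that $0<\tau\le\frac12$ and
$$
|\xi-\xi'|_\infty\le\tau,\qquad |I_j-I_j'|\le\tau\rho_j^2 .
$$
The two sets of data may coincide.

Replace each of $y=I,\psi_n,\chi_n$ by $y+\zeta(y'-y)/\tau$, where $\zeta$ is complex and $|\zeta|<1$, keeping the same notation. Put $\mathcal R_n=\mathcal R_n(\xi)\cup\mathcal R_n(\xi')$. Directly from the definitions, and uniformly in $\zeta$,
$$
|I_j|\le2\rho_j^2,\qquad |\chi_n(\ell)|\le3|\ell|\delta_n^{-2}\mathbf 1_{\mathcal R_n}(\ell),
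$$
$$
|\psi_n(\ell)|\le2|\ell|\delta_k^{-2}\quad\text{if $k=n$, or if $k<n$ and $\ell\notin\mathcal R_k$.} \tag{8}
$$

### 4.2. Norms adapted to the frequency

Allow marks with $\ell(A)\in\mathcal R_n$, and define
$$
\phi_n(A,a)=\inf_T\Big(\Gamma c(T)-100\sum_{B\text{ mark of }T}L(B)\Big).
$$
The infimum is over all derivations with result $(A,a)$ whose marks have level $<n$.

Apply Proposition 5 separately to the marks resonant for $\xi$ and to those resonant for $\xi'$. This gives the lower bound in
$$
0\le\phi_{n+1}\le\phi_n\le\Gamma c . \tag{9}
$$
The other two inequalities are immediate. Rules 2 and 4 give
$$
\phi_n(A+A'-b-\bar b,a)\le\phi_n(A,a)+\phi_n(A',\bar b)\quad\text{whenever the joining is allowed}, \tag{10}
$$
$$
e^{\phi_{n+1}(A,a)}\le\delta_n^{100}e^{\phi_n(A,a)}\quad\text{if $A$ is reduced and $\ell(A)\in\mathcal R_n$}. \tag{11}
$$
By rule 3, deleting a non-root pair does not increase $\phi_n$.

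For $s\ge1$ define
$$
\|F\|_{n,s}=\sup_a\sum_{A\ni a}|F_A|\,A_a\,\rho^A\rho_a^{-2}\,e^{s(|A|-2)+\phi_n(A,a)},
$$
where $\rho_{(j,\sigma)}=\rho_j$. These complete norms decrease with $n$ and increase with $s$. By (9), $F$ converges absolutely on the ball $|u|_\rho\le e^s$, and on that ball
$$
|X_F(u)|_\rho\le e^s\|F\|_{n,s}. \tag{12}
$$
Also by (9), every one of these norms of a diagonal Hamiltonian $M=\sum\mu_j|u_j|^2$ equals $\|M\|:=\sup|\mu_j|$.

**The nonlinearity.** Consider a rooted word of length $2q+2$, with root site $j$ and main site $j'$. Momentum conservation gives
$$
\rho_{j'}/\rho_j\le(2q+1)^p\prod_{\text{side sites }k}\langle k\rangle^2 .
$$
In the convolution $(|u|^{2q}u)_j$, the main letter has $2q+1$ possible positions, and its site is determined by the other sites. For small $\varepsilon$ it follows that
$$
\|P\|_{0,3}\le\sum_{q\ge1}|f_q|(2q+1)^{p+1}\Big(e^3\varepsilon\sum_k\langle k\rangle^{2-p}e^{\Gamma w(k)}\Big)^{2q}\le C\varepsilon^2\le\delta_0^{101}. \tag{13}
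$$

**Brackets.** The contribution of $(A,A',b)$ to $\{F,G\}$ has modulus $|F_AG_{A'}|A_bA'_{\bar b}$. The multiplicity of $a$ in the resulting word is $(A-b)_a+(A'-\bar b)_a$. Apply (10) to each of these two terms, and write $\mathcal NF=\sum|A|F_Au^A$. In each of our norms this gives
$$
\|\{F,G\}\|\le\|\mathcal NF\|\,\|G\|+\|F\|\,\|\mathcal NG\| .
$$
For $0<\kappa\le1$ we have $|A|e^{-\kappa(|A|-2)}\le3/\kappa$. Hence, for $0<\kappa,\kappa'\le1$,
$$
\|\{F,G\}\|_{n,s}\le3\Big(\frac1\kappa+\frac1{\kappa'}\Big)\|F\|_{n,s+\kappa}\|G\|_{n,s+\kappa'}. \tag{14}
$$
Applying (14) $r$ times, with loss $\kappa/r$ each time, gives
$$
\frac1{r!}\|\operatorname{ad}_S^rF\|_{n,s}\le\Big(\frac{17\|S\|_{n,s+\kappa}}\kappa\Big)^r\|F\|_{n,s+\kappa}. \tag{15}
$$

**Projections.** Write a monomial as $u^{A_0}\prod_j(u_j\bar u_j)^{\mu_j}$, where $A_0$ has no conjugate pair. Expand the product in the variables $J_j=u_j\bar u_j-I_j$. Let $\Pi^0$ and $\Pi^1$ retain the terms of degree $0$ and $1$ in $J$ respectively, and put $\Pi=\Pi^0+\Pi^1$.

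These projections commute with the multipliers, and their ranges contain only reduced words. Replacing a pair $u_j\bar u_j$ by $I_j$ multiplies the contribution of a monomial to the norm by at most $2e^{-2s}\le\frac12$. Therefore
$$
\|\Pi^0\|\le1,\qquad\|\Pi^1\|\le\sup_{N\in\mathbb N}3N2^{-N}\le2 .
$$

On polynomials, before constants are discarded, $\ker\Pi^0$ is the ideal $\mathcal J$ generated by the $J_j$, and $\ker\Pi=\mathcal J^2$. Any bracket with an element of $\mathcal J^2$ lies in $\mathcal J$. Since the $J_j$ Poisson commute, we also have $\{\mathcal J,\mathcal J^2\}\subset\mathcal J^2$. Hence
$$
\Pi\{S,R\}=\Pi^1\{\Pi^0S,R\}\qquad\text{for }R=(1-\Pi)F. \tag{16}
$$
This extends from monomials to series by absolute convergence.

**Small divisors.** Put $s_n=1+2^{-n}$ and $\kappa_n=2^{-n}/20$, so that $s_{n+1}=s_n-10\kappa_n$. For small $\varepsilon$ we have $100/\kappa_n\le\delta_n^{-1}$ for all $n$. If $F$ contains only reduced words and $k\le n$, then
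$$
\|\psi_nF\|_{n,s}\le\delta_k^{-3}\|F\|_{k,s+\kappa_k},\qquad
\|\chi_nF\|_{n+1,s}\le\delta_n^{97}\|F\|_{n,s+\kappa_n}. \tag{17}
$$

In both bounds, the loss in $s$ absorbs the factor $|\ell|\le|A|$ in (8). The second bound then follows from (11). The first follows from (8) unless $k<n$ and $\ell\in\mathcal R_k$. In that case let $i<n$ be the largest index with $\ell\in\mathcal R_i$. Then $|\psi_n(\ell)|\le2|\ell|\delta_{i+1}^{-2}=2|\ell|\delta_i^{-3}$, while $e^{\phi_n}\le\delta_i^{100}e^{\phi_k}$ by (11). This proves (17).

### 4.3. The iteration

Starting from $P_0=P$, we construct Hamiltonians $P_n$, generators $S_n$ and diagonal counterterms $M_n$. The induction hypothesis at step $n$ is
$$
\|\Pi P_n\|_{n,s_n}\le\delta_n^{100}, \tag{18}
$$
together with the following bounds for all $k<n$:
$$
\|M_k\|\le\delta_k^{95},\qquad\|S_k\|_{k,s_k-3\kappa_k}\le\delta_k^{88},\qquad\|P_{k+1}-P_k\|_{k+1,s_k-4\kappa_k}\le\delta_k^{80}. \tag{19}
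$$
For $n=0$ this follows from (13).

Assume it at step $n$. Let $\mathcal T_k=e^{\operatorname{ad}_{S_{k-1}}}\cdots e^{\operatorname{ad}_{S_0}}$, with $\mathcal T_0=1$. For diagonal $M$, (15) gives inductively
$$
\|\mathcal T_kM\|_{k,s_k}\le2\|M\|\quad(k\le n),\qquad
\|(\mathcal T_{k+1}-\mathcal T_k)M\|_{k,s_k-4\kappa_k}\le\delta_k^{80}\|M\|\quad(k<n). \tag{20}
$$

Put $R=(1-\Pi)P_n$, so that $\|R\|_{n,s_n}\le1$. Write $P_n=P_0+\sum_{k<n}(P_{k+1}-P_k)$ and apply (14) term by term, with $\kappa'=1$ for $P_0$ and $\kappa'=\kappa_k$ for the increments. This gives
$$
\|\{F,R\}\|_{n,s}\le\kappa^{-1}\|F\|_{n,s+\kappa}\qquad(1\le s\le s_n,\ 0<\kappa\le1).
$$

Define the linear operator
$$
\mathcal LF=\Pi F+\Pi^1\{\psi_n\Pi^0F,R\}.
$$
By (17) and the last estimate,
$$
\|\mathcal LF\|_{n,s}\le\delta_k^{-4}\|F\|_{k,s+2\kappa_k}\qquad(k\le n,\ 1\le s\le s_n). \tag{21}
$$

For a series $F$ of reduced words, let $[F]$ be its part with $\ell=0$. This part is diagonal. If $M$ is diagonal then $\mathcal LM=M$. So (20) and (21) give
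$$
\|[\mathcal L\mathcal T_nM]-M\|\le\sum_{k<n}\delta_k^{76}\|M\|\le\tfrac12\|M\|.
$$
Write $\delta=\delta_n$ and $\kappa=\kappa_n$. By a Neumann series, there is a unique bounded diagonal $M_n$ with
$$
[\mathcal L(\Pi P_n+\mathcal T_nM_n)]=0,
$$
and it satisfies $\|M_n\|\le2\delta^{96}$.

Set
$$
E=\Pi P_n+\mathcal T_nM_n,\qquad G=\mathcal LE,\qquad S_n=\psi_nG,\qquad Y=\chi_nG-G .
$$
Then (17), (20) and (21) give, in turn,
$$
\|E\|_{n,s_n}\le\delta^{95},\quad\|G\|_{n,s_n-2\kappa}\le\delta^{91},\quad\|S_n\|_{n,s_n-3\kappa}\le\delta^{88},\quad\|\chi_nG\|_{n+1,s_n-3\kappa}\le\delta^{188}.
$$
Define $P_{n+1}$ and the remainder $Q$ by
$$
P_{n+1}=e^{\operatorname{ad}_{S_n}}(R+E)+\sum_{r\ge0}\frac{\operatorname{ad}_{S_n}^rY}{(r+1)!}=R+E+\{S_n,R\}+Y+Q. \tag{22}
$$

In the norm $\|\cdot\|_{n+1,s_n-4\kappa}$, estimate (15) gives $\|\{S_n,R\}\|\le\delta^{87}$ and $\|Q\|\le\delta^{170}$. Since $R+E=P_n+\mathcal T_nM_n$, the bounds (19) hold for $k=n$.

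Finally, $\Pi^0S_n=\psi_n\Pi^0E$. So (16) gives $\Pi(E+\{S_n,R\})=G$, and therefore
$$
\Pi P_{n+1}=\chi_nG+\Pi Q .
$$
Its norm is at most $\delta^{188}+3\delta^{170}\le\delta^{150}=\delta_{n+1}^{100}$. This closes the induction.

### 4.4. Convergence and dependence on the data

Let $\varphi_n$ be the time-one flow of $X_{S_n}$. By (12) and Cauchy's estimate, it maps the ball $|u|_\rho\le e^{s_{n+1}}$ into the ball of radius $e^{s_n}$. On the smaller ball,
$$
|\varphi_n-\mathrm{id}|_\rho\le8\delta_n^{88},\qquad\|d\varphi_n-1\|\le\delta_n^{85}.
$$
Hence the maps $\Phi_n=\varphi_0\circ\dots\circ\varphi_{n-1}$ have invertible differentials, and they converge uniformly on the ball of radius $e$ to a holomorphic map $\Phi$. Write $\sum_nM_n=\sum_j\lambda_j|u_j|^2$. Then
$$
|\lambda|_\infty\le\delta_0^{80},\qquad|\Phi-\mathrm{id}|_\rho\le\delta_0^{80}=\varepsilon^{4/3}.
$$

All these objects arise from algebraic operations, integrals and uniformly bounded limits. Their coordinates are therefore holomorphic in $\zeta$ and Borel in the data.

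The recursion itself does not involve the norms. So its output at $\zeta=0$ depends only on $(\xi,I)$; call it $(\lambda_{\xi,I},\Phi_{\xi,I})$. Its output at $\zeta=\tau$ is $(\lambda_{\xi',I'},\Phi_{\xi',I'})$. By the Schwarz lemma, the two outputs differ by at most $2\varepsilon^{4/3}\tau$. For data at distance greater than $\frac12$, the supremum bound gives a Lipschitz bound directly.

For $z\in\mathbb B$, take $I_j=|z_j|^2$ and put
$$
\lambda(\xi,z)=\lambda_{\xi,I},\qquad\Psi(\xi,z)=\Phi_{\xi,I}(z),
$$
identifying $z$ with $(z,\bar z)$. At $\zeta=0$ the recursion preserves real Hamiltonians, so $\lambda$ is real and $\Phi$ respects this identification. Cauchy's estimate in $z$ now gives assertion 1.

Each coordinate of $X_{S_n}$ is a uniform limit of polynomials in finitely many variables. It is thus continuous on the relevant closed ball for the product topology. This continuity passes to the flows by Picard iteration, and to $\Phi$ by uniform convergence. This proves assertion 2. By Cauchy's formula, $(z,v)\mapsto d\Phi(z)v$ is also continuous for the product topology when $|z|_\rho\le1$ and $v$ is bounded.

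### 4.5. Invariance

Take $\zeta=0$. Since $[G]=0$, we have $Y=\{S_n,D\}$ at each step. So (22) gives, up to constants,
$$
H_n\circ\Phi_n=D+P_n,\qquad\text{where } H_n=D+\sum_{k<n}M_k+P .
$$
These are identities between holomorphic functions, because $\sum\langle j\rangle^2\rho_j^2<\infty$.

The $P_n$ converge to a limit $P_\infty$ in the norm with $s=1$ and $\phi=0$. The projection $\Pi$ is bounded in this norm too, so $\Pi P_\infty=0$. Thus $P_\infty$ is an absolutely convergent sum of elements of $\mathcal J^2$. It follows that $X_{P_\infty}=0$ on the torus $\{|z_j|^2=I_j\text{ for all }j\}$.

Keep $I$ fixed, and first let $z\in\mathbb B$ be finitely supported, so that $|X_D(z)|_\rho<\infty$. Since $\Phi_n$ is symplectic with invertible differential,
$$
X_{H_n}(\Phi_n(z))=d\Phi_n(z)X_{D+P_n}(z).
$$
Let $n\to\infty$, put $H=D+\sum\lambda_j|u_j|^2+P$, and integrate along $z(t)=e^{-i\omega t}z$. Coordinate by coordinate, we get
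$$
\Phi(z(t))-\Phi(z)=\int_0^t\Big(X_H\big(\Phi(z(t'))\big)-d\Phi(z(t'))X_{P_\infty}(z(t'))\Big)dt'.
$$
By truncation, product continuity and dominated convergence, this identity holds for all $z\in\mathbb B$. If $|z_j|^2=I_j$ for all $j$, the last term vanishes. This proves assertion 3 and completes the proof of Proposition 6. ∎

## 5. Proofs of the theorems

**Proof of Theorem 2.** Take $\rho_j=a_j=\varepsilon\langle j\rangle^{-p}$. For $\xi\in\mathcal G$ put
$$
V=\xi+\lambda(\xi,a),\qquad U(\theta)=\Psi(\xi,e^{i\theta}a).
$$
The map $U$ is injective because $\Psi-z$ has Lipschitz constant less than $1$. Its coordinates are continuous and bounded by $2\rho_j$, so it is continuous into $H^s$ for $s<p-d/2$. The frequency is rationally independent by Section 2, and the remaining properties follow from Proposition 6. By (5), the exceptional set has measure at most $4\varepsilon^{\nu/360}\le\varepsilon^{\nu/400}$. ∎

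**Proof of Theorem 1.** Here $d=1$, $m=0$, $\nu=1$ and $\Xi=[-1,1]^{\mathbb Z}$.

For (a), use the profile $\rho=a$. For (b), use $\rho_j=r_j\langle j\rangle^{-p}$ with the frequency envelope
$$
r_j=2\sum_k\big(\langle j-k\rangle^{-2}+\langle j+k\rangle^{-2}\big)\langle k\rangle^p|u_k^0| .
$$
Then $\|r\|_{\ell^2}\le10\varepsilon$, so $\rho$ is a $10\varepsilon$-profile, and $|u^0|_\rho\le\frac12$. In this case we apply Proposition 6 with $10\varepsilon$ in place of $\varepsilon$.

*Solving for the frequency.* Extend each real coordinate of $\Theta=(\lambda,\Psi-z)$ from $\mathcal G\times\mathbb B$ to $\Xi\times\mathbb B$ by McShane's infimum formula, and truncate it at its original bound. The supremum and the Lipschitz constant of $\Theta$ at most double. By the contraction principle, for every $V\in[-\frac12,\frac12]^{\mathbb Z}$ we can solve uniquely
$$
\xi=V-\lambda(\xi,a)\quad\text{in case (a)},\qquad(\xi,z)=(V,u^0)-\Theta(\xi,z)\quad\text{in case (b)}.
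$$
In both cases, $V\mapsto\xi(V)-V$ has Lipschitz constant at most $\frac12$ in $\ell^\infty$.

The strict sublevel sets of the extended coordinates are projections of Borel sets. So these coordinates are universally measurable. The same holds for $\xi(V)$, which is a limit of their iterates.

*The law of $\xi(V)$ is tame.* Let $\Sigma\subset\mathbb Z$ be finite, and fix $V_j$ for $j\notin\Sigma$. The map $V_\Sigma\mapsto\xi_\Sigma$ is injective, and its inverse is $2$-Lipschitz in the supremum norm. So $\xi_\Sigma$ has density at most $2^{|\Sigma|}$, and $\xi_\Sigma\bmod1$ has density at most $4^{|\Sigma|}$.

Given linearly independent $k_1,\dots,k_r$, take $\Sigma$ to be the union of their supports. Under Haar measure the variables $\xi\cdot k_i\bmod1$ are independent and uniform. The probability in (2) is therefore at most
$$
4^{|\Sigma|}\prod_i2\epsilon_i\le\prod_ie^{3q(k_i)}\epsilon_i .
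$$

*Conclusion.* By (5), $\xi(V)\in\mathcal G$ outside a set of probability at most $4(10\varepsilon)^{1/360}\le\varepsilon^{1/400}$. For such $V$, part (a) follows as in the proof of Theorem 2.

In case (b), the function $u(t)=\Psi(\xi,e^{-i\omega t}z)$ solves (1) with potential $V$, and $u(0)=u^0$. Since $r\in\ell^2$, the map $\theta\mapsto\Psi(\xi,e^{i\theta}z)$ is continuous from the compact group $\mathbb T^{\mathbb Z}$ into $H^p$. Hence $u$ is almost periodic in $H^p$. It is the unique solution in $C(\mathbb R,H^p)$ with this datum, because $H^p$ is an algebra. Finally,
$$
|u_j(t)-e^{-i\omega_jt}u_j^0|\le2(10\varepsilon)^{5/4}\rho_j .
$$
So the $H^p$ norm of the difference is at most $2(10\varepsilon)^{9/4}\le\varepsilon^2$. ∎

## References

[B1] J. Bourgain, *Recent progress on quasi-periodic lattice Schrödinger operators and Hamiltonian PDEs*, Russian Math. Surveys 59 (2004), 231–246.

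[B2] J. Bourgain, *On invariant tori of full dimension for 1D periodic NLS*, J. Funct. Anal. 229 (2005), 62–94.

[BCGP] L. Biasco, L. Corsi, G. Gentile, M. Procesi, *Asymptotically full measure sets of almost-periodic solutions for the NLS equation*, arXiv:2412.02648.

[BGR] J. Bernier, B. Grébert, T. Robert, *Infinite dimensional invariant tori for nonlinear Schrödinger equations*, arXiv:2412.11845.

[BMP1] L. Biasco, J. E. Massetti, M. Procesi, *An abstract Birkhoff normal form theorem and exponential type stability of the 1d NLS*, Comm. Math. Phys. 375 (2020), 2089–2153.

[BMP2] L. Biasco, J. E. Massetti, M. Procesi, *Almost-periodic invariant tori for the NLS on the circle*, Ann. Inst. H. Poincaré Anal. Non Linéaire 38 (2021), 711–758.

[BMP3] L. Biasco, J. E. Massetti, M. Procesi, *Small amplitude weak almost periodic solutions for the 1d NLS*, arXiv:2106.00499.

[BP] J. Bernier, M. Procesi, *Lagrangian invariant tori for completely resonant nonlinear Schrödinger equations*, arXiv:2610.26044.

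[C] H. Cong, *The existence of full dimensional KAM tori for nonlinear Schrödinger equation*, Math. Ann. 390 (2024), 671–719.

[CLSY] H. Cong, J. Liu, Y. Shi, X. Yuan, *The stability of full dimensional KAM tori for nonlinear Schrödinger equation*, J. Differential Equations 264 (2018), 4504–4563.

[CWW] H. Cong, X. Wu, Y. Wu, *The existence of full dimensional tori for d-dimensional nonlinear Schrödinger equation*, arXiv:2106.13160.

[K] S. B. Kuksin, *Fifteen years of KAM for PDE*, Amer. Math. Soc. Transl. Ser. 2, 212 (2004), 237–258.

[PS] M. Procesi, L. Stolovitch, *About linearization of infinite-dimensional Hamiltonian systems*, arXiv preprint, August 2021.

[TL] Z. Tong, Y. Li, *Nonpersistence of full-dimensional tori with polynomial decay in nonlinear Schrödinger equations*, arXiv:2610.22072.
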